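# On Sharing, Memoization, and Real Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether sharing and memoization can be had at constant cost when only a bounded number of pointers may lead to a node. We first show that Schönhage's storage modification machines maintain a memo table over a maximally shared heap in real time. We then prove that an on-line machine with at most $\Delta$ pointers into each node needs $\Omega\big(n\sqrt{\log n/\log\log n}\,/\log\Delta\big)$ steps for the same task. It follows that Kolmogorov–Uspensky machines cannot simulate storage modification machines in real time, or even on-line in linear time. This answers a question left open by Schönhage in 1980.

## 1 Introduction

The usual sequential machine models simulate each other with polynomial overhead, so the choice among them does not affect polynomial time. It may well affect linear time. To decide what counts as one elementary step of an algorithm, models have to be compared up to a constant factor.

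Two classical proposals describe such a step as a local change to a graph. A *Kolmogorov–Uspensky machine* (KUM) [8] works on an undirected graph of bounded degree. A *storage modification machine* (SMM) of Schönhage [14] works on a directed graph in which the out-degree is bounded but the in-degree, or *fan-in*, is not. Both models are stronger than Turing machines in real time [6, 14], and an SMM simulates any KUM in real time.

Whether the converse simulation exists was left open in [14], and the question was taken up by Gurevich [7]. The two models differ in just one respect: an SMM can *share* a node among arbitrarily many others. Routing the incoming pointers through balanced trees removes this sharing at a logarithmic cost per step. We know of no earlier proof that some unbounded cost is necessary.

In this paper, we obtain such a proof from the evaluation mechanism of Avanzini and Dal Lago [1]. They store every value once, in a maximally shared heap, and index a cache of results by heap locations. They show that treating cache lookups as free is harmless up to a polynomial. We show that, up to a constant factor, this mechanism separates the two models. Our contributions are as follows.

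1. We define a language $\mathsf{Memo}$, whose words describe updates to a cache and lookups along lists of keys. Maximal sharing lets an SMM decide it in real time (Proposition 4.3).

2. We prove a *trade-off between time and sharing* (Theorem 5.4). A machine that decides $\mathsf{Memo}$ on-line in time $T(n)$, with fan-in at most $\Delta(n)\ge2$, satisfies
$$T(n)\cdot\log\Delta(n)=\Omega\Big(n\sqrt{\log n/\log\log n}\Big).$$
The bound concerns total time, and nothing is assumed about how data is represented.

3. We conclude that KUMs do not simulate SMMs in real time (Corollary 5.5). The simulation remains impossible if its cost may be amortized over the whole on-line computation.

### 1.1 Related Work

The variants of pointer machines are surveyed in [2]. Ben-Amram and Galil [3] separate pointers from addresses, and Pippenger [13] separates pure from impure Lisp. Both results concern on-line computation, as ours does, but they rely on data items that cannot be taken apart or compressed. Our inputs are words over a finite alphabet. Memoization goes back to Michie [11], and maximal sharing is the hash-consing of Goto [5].

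The lower bound borrows two ideas from the cell-probe model. One is the division of the past into epochs of geometrically growing length, due to Fredman and Saks [4]. The other is cell sampling [15, 12]. Larsen [9] combined the two. When answers are short, the combination meets an obstacle studied by Larsen, Weinstein and Yu [10]: a decoder cannot tell which queries its sample resolves. We also recall two recent developments, neither of which is used here. Ko treats this obstacle by adding a verification round, and cell-probe bounds have been applied to the real-time automata behind parsing expression grammars.

No cell-probe bound gives our result directly, since $\mathsf{Memo}$ needs only constantly many probes per symbol in that model. What we add is a way of charging a computation for whole neighbourhoods of nodes, together with a decoder that is told at which moments it enters a modified neighbourhood.

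## 2 The Need for Unbounded Fan-In

This section explains the task and the proof informally. We maintain a *cache*, which holds one bit for every key, and many *lists* of keys. An update changes the bit of one key. A *scan* names a list and asks for the current bits of its keys, one after the other.

With sharing, each key is a single node carrying its bit, and list cells point to it. The lists $A=(p,q)$ and $B=(q,s)$ are stored like this:

```
A:  o ----> o                B:  o ----> o
    |       |                    |       |
    v       +------> [q] <-------+       v
   [p]                                  [s]
```

An update of $q$ changes one node and is at once visible from every list. A scan spends constant time per key.

With bounded fan-in, both obvious solutions are slow. If each list has its own copy of the bit, an update must visit all the copies. If the list cells reach $q$ through a tree, every lookup must climb that tree. A machine might, however, mix these solutions, reorganize its heap during scans, or store combinations of bits. The proof has to exclude all of this, and it has three steps.

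First, a computation of $t$ steps stays inside roughly $t/r$ balls of radius $r$. So a fast scan visits far fewer balls than it prints bits.

Second, we divide the keys into classes of rapidly growing size and rewrite each class cyclically. The bits of a small class are then always recent, and those of a large class are mostly older. Each visited ball is charged to at most one class, according to the age of its most recent modification. Some class is charged very few balls.

Third, with bounded fan-in a modified node lies in few balls. A small portion of the balls charged to that class can therefore be written down in a short message. This message predicts the bits of the class on so many lists that a counting argument yields a contradiction. With unbounded fan-in this step fails, since $[q]$ lies in a ball of every list containing $q$.

## 3 Preliminaries

All logarithms are binary.

**Pointer Machines.** We use one formalism for both models.

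**Definition 3.1.** A *pointer machine* has a finite control, $\kappa$ registers and a *heap* of nodes, initially empty. Each node has a label from a finite set and $d$ pointer fields. Together these form its *content*. A register or field holds a node or $\mathsf{nil}$. In one step the machine can do one of the following, where $X,Y$ are registers:

- read an input symbol and branch on it, or print a bit;
- assign $X:=Y$, $X:=\mathsf{nil}$, $X:=Y.i$ or $X.i:=Y$, where $i$ is a field;
- create a node with a default label and $\mathsf{nil}$ fields, and place it in $X$;
- set or test the label of the node in $X$, or test whether $X=Y$.

Nodes that cannot be reached from the registers are discarded. The *fan-in* of a heap is the largest number of fields pointing to one node.

A step *writes* a node if it creates it or assigns to its label or one of its fields. Each step writes at most one node. In the analysis, we name a node by the number of the step that created it. The machine has no access to these names.

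**Definition 3.2.** A machine decides a language *on-line* if, after reading each symbol and before reading the next, it prints one bit telling whether the input so far belongs to the language. Its *time* $T(n)$ is the largest number of steps up to the $n$-th printed bit. It has *fan-in* $\Delta(n)$ if no heap arising on inputs of length at most $n$ has larger fan-in. It works in *real time* if the number of steps between consecutive reads is bounded by a constant.

Following [14], one machine *simulates another in real time* if it performs the same reads and prints in the same order, and the time between consecutive such events grows by at most a constant factor.

**Remark 3.3.** Pointer machines are a notational variant of SMMs. The registers become fields of Schönhage's centre node, and $\mathsf{nil}$ and the labels become pointers to finitely many special nodes.

A KUM stores a labelled undirected graph of bounded degree, with distinct labels on the edges at each vertex. One step rewrites a neighbourhood of fixed radius around an active vertex. Represent each edge by two opposite pointers. A step of the KUM then takes boundedly many steps of a pointer machine, and the fan-in stays bounded. Hence every KUM is simulated in real time by a pointer machine of constant fan-in.

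**Balls and Centres.** Fix a heap $H$ of fan-in at most $\Delta$ and an integer $r\ge1$, and put $\Gamma=1+\max(d,\Delta)$. The *ball* $B_H(c)$ consists of the nodes reachable from $c$ along at most $r$ pointers, with their contents. Counting paths forwards and backwards gives:

$$\text{every ball has at most }\Gamma^r\text{ nodes, and every node lies in at most }\Gamma^r\text{ balls.}\tag{1}$$

Consider a sequence of steps that starts with heap $H$. A node of $H$ is *discovered* when it first appears in a register. The nodes held in registers at the start are *roots*.

Any other node $v$ of $H$ is discovered by a step $X:=Y.i$. The field read by this step has not been assigned since the start, for otherwise $v$ would already have been in a register. So the field belongs to a previously discovered node $u$ of $H$, and it points to $v$ in $H$. We call $u$ the *parent* of $v$.

The discovered nodes thus form a forest whose edges are pointers of $H$. For $0\le\rho<r$, the *$\rho$-centres* are the roots and the nodes whose depth in this forest is congruent to $\rho$ modulo $r$. We list them in order of discovery, starting with the roots in register order.

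**Lemma 3.4 (Covering).** *Consider $t$ steps starting with heap $H$.*

1. *For every $\rho$, each discovered node lies in $B_H(c)$, where $c$ is the nearest $\rho$-centre among its ancestors, itself included.*
2. *For some $\rho$, there are at most $\kappa+t/r$ $\rho$-centres.*

*Proof.* Going up from a node, we meet a root or a depth congruent to $\rho$ within $r-1$ edges. This proves the first claim. For the second, there are at most $\kappa$ roots and at most $t$ other discovered nodes. Some residue class of depths contains at most $t/r$ of the latter. ∎

The steps in question are determined by the initial control state and registers, the input, and the contents in $H$ of the discovered nodes.

## 4 Memo Tables, Formally

We first define the language and decide it in real time. We then construct the inputs used in the lower bound.

**The Language.** The alphabet is $\{0,1,\mathsf{open},\mathsf{add},\mathsf{store}_0,\mathsf{store}_1,\mathsf{read}\}$. Its symbols act on an abstract state with the following components:

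- a *buffer* $w\in\{0,1\}^*$, initially empty;
- for every binary word $u$, a bit $C(u)$, initially $0$, and a list $\Lambda(u)$ of binary words, initially empty;
- the name $R$ of the open list, initially the empty word, and a *cursor* $i$, initially $0$.

| Symbol | Effect |
|---|---|
| $0$, $1$ | append the symbol to $w$ |
| $\mathsf{open}$ | set $R:=w$ and $i:=0$, then clear $w$ |
| $\mathsf{add}$ | append the key $w$ to $\Lambda(R)$, then clear $w$ |
| $\mathsf{store}_z$ | set $C(w):=z$, then clear $w$ |
| $\mathsf{read}$ | if $\Lambda(R)$ has more than $i$ entries, increase $i$ and *answer* $C(k)$, where $k$ is the $i$-th entry for the new value of $i$ |

In all other cases the answer is $0$.

**Definition 4.1.** $\mathsf{Memo}$ is the set of nonempty words whose last symbol has answer $1$.

**Example 4.2** (continued from Section 2). Let $p,q,s$ be the keys $0,1,10$, and let $A,B$ have the names $00,01$. The word
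$$00\ \mathsf{open}\ 0\ \mathsf{add}\ 1\ \mathsf{add}\ \ 01\ \mathsf{open}\ 1\ \mathsf{add}\ 10\ \mathsf{add}$$
builds the two lists. If it is followed by $1\ \mathsf{store}_1\ 00\ \mathsf{open}\ \mathsf{read}\ \mathsf{read}$, the two reads have answers $0$ and $1$.

**Proposition 4.3.** *Some pointer machine, and hence some SMM, decides $\mathsf{Memo}$ in real time.*

*Proof.* We keep the heap maximally shared: every word $u$ that has been in the buffer is represented by exactly one node $[u]$. Two of its fields point to $[u0]$ and $[u1]$, if these exist. Its label is $C(u)$. As in [1], the cache is thus indexed by locations.

The list $\Lambda(u)$ is a chain of cells, linked by $\mathit{next}$ fields and starting at $[u].\mathit{next}$. The cell for a key $k$ points to $[k]$. A field $[u].\mathit{last}$ points to the final cell, or to $[u]$ if the list is empty. Registers hold the node of the empty word, $[w]$, $[R]$, and the $i$-th cell of $\Lambda(R)$, which is $[R]$ when $i=0$.

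On a bit $z$, the machine follows the pointer from $[w]$ to $[wz]$, creating and initializing that node if it is missing. This is the lookup-or-allocate operation of [1], and it preserves maximal sharing. The symbol $\mathsf{store}_z$ sets one label, $\mathsf{open}$ copies registers, and $\mathsf{add}$ links one new cell. On $\mathsf{read}$, the machine advances to the next cell, if there is one, and prints the label of the node this cell points to. Each symbol takes a bounded number of steps. ∎

**Layouts.** Let $E$ be a power of two, and put
$$b=E\log E,\qquad \beta=2^b,\qquad D=12b,\qquad a=3Eb,\qquad m_e=\beta^e\quad(0\le e\le E).$$
Throughout, $E$ is assumed to be sufficiently large. The threshold may depend on the machine under consideration, but on nothing else.

Fix disjoint sets $K_1,\dots,K_E$ of $a$-bit keys with $|K_e|=m_e$. We call $K_e$ the *class* $e$. A *layout* assigns to every list name $R\in\{0,1\}^a$ and every class $e$ a sequence $S_e(R)$ of $D$ keys from $K_e$. The name $R$ is *stale* for a set $K\subseteq K_e$ if $S_e(R)$ contains fewer than $D/2$ distinct keys outside $K$.

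**Lemma 4.4 (Expansion).** *There is a layout such that, for every class $e$ and every $K\subseteq K_e$ with $|K|\le m_e/\sqrt\beta$, fewer than $m_e$ names are stale for $K$.*

*Proof.* Draw all entries independently and uniformly, and fix $e$ and $K$. We have $D\le\sqrt\beta\le m_e/\sqrt\beta$. So, whatever the earlier entries of $S_e(R)$ are, the next entry falls into $K$ or repeats one of them with probability at most $2/\sqrt\beta$. If $R$ is stale, this happens at least $D/2$ times. Hence $R$ is stale with probability at most
$$q=2^D(2/\sqrt\beta)^{D/2}=2^{18b-3b^2}.$$
Since $b=E\log E$, we have $2^aq\le1/8$. Different names are independent, so at least $m_e$ of them are stale with probability at most $(2^aq)^{m_e}\le8^{-m_e}$. Summing over $K$ and $e$ gives at most $\sum_e2^{m_e}8^{-m_e}<1$. ∎

We fix such a layout. It will be part of the input, so its existence is all we need.

Fix a class $e$ and write $m=m_e$. A *predictor* is a partial function $g$ from list names to $\{0,1\}^D$. Given $x\colon K_e\to\{0,1\}$, we say that $g$ is *right at* $R$ if $g(R)$ is the sequence of values of $x$ along $S_e(R)$. Put $\gamma=2^{1-3b}$. The predictor *fits* $x$ if the number of names at which it is right is at least
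$$\max\big(2m,\ \gamma\,|\mathrm{dom}\,g|\big).$$

**Lemma 4.5 (Prediction).** *A predictor fits at most a fraction $2^{-m/(8\sqrt\beta)}$ of all $x\colon K_e\to\{0,1\}$.*

*Proof.* Let $A=\mathrm{dom}\,g$, which we may assume nonempty, and let $h=\lfloor m/(D\sqrt\beta)\rfloor$. Then
$$m/(2\sqrt\beta)\le hD\le m/\sqrt\beta.$$
Call a sequence $R_1,\dots,R_h\in A$ *fresh* if no $R_i$ is stale for the set of keys occurring in $S_e(R_1),\dots,S_e(R_{i-1})$. We count the pairs of an $x$ and a fresh sequence such that $g$ is right at every member of the sequence.

A fresh sequence involves at least $hD/2$ distinct keys, and $g$ prescribes the value of $x$ on them. So there are at most $|A|^h2^{m-hD/2}$ pairs.

Suppose that $g$ fits $x$, and choose $R_1,\dots,R_h$ in turn among the names at which $g$ is right. At each turn, Lemma 4.4 excludes fewer than $m$ names, which is at most half of the candidates. So $x$ occurs in at least $(\gamma|A|/2)^h$ pairs.

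The fraction of fitted $x$ is therefore at most
$$(2/\gamma)^h\,2^{-hD/2}=2^{-hD/4}\le2^{-m/(8\sqrt\beta)}.\qquad∎$$

**The Hard Inputs.** Given a large $n$, let $E$ be the largest power of two with $2^{4Eb}\le n$. Then
$$\log n=\Theta(Eb)=\Theta(E^2\log E),\qquad E=\Theta\big(\sqrt{\log n/\log\log n}\big).\tag{2}$$

The input starts with a fixed *setup*. For each name $R\in\{0,1\}^a$, the setup opens the list $R$ and adds the keys of $S_1(R),\dots,S_E(R)$ in this order. Its length is $2^a(a+1)(DE+1)\le n/2$.

The setup is followed by $N$ *rounds*. Round $\tau$ is the word
$$k_\tau\ \mathsf{store}_{z_\tau}\ \ \underbrace{R_\tau\ \mathsf{open}\ \mathsf{read}^{DE}}_{\text{the scan of round }\tau}.$$
The bits $z_\tau$ and the names $R_\tau\in\{0,1\}^a$ are independent and uniformly random. The keys follow a fixed schedule: for $e=1+(\tau\bmod E)$, the key $k_\tau$ is number $\lfloor\tau/E\rfloor\bmod m_e$ of $K_e$, counting from zero.

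A round has length $L=2a+2+DE\le19Eb$. We take $N=\lfloor n/(2L)\rfloor$, so that the input has length at most $n$. Put $w_e=Em_e$ for $0\le e\le E$. The schedule ensures the following for $1\le e\le E$:

$$\text{in any }w_e\text{ consecutive rounds, each key of }K_e\text{ is stored exactly once.}\tag{3}$$

## 5 Bounded Fan-In is Too Weak for Linear Time

Fix a pointer machine that decides $\mathsf{Memo}$ on-line, in time $T$ and with fan-in $\Delta\ge2$. Fix a large $n$, and take the parameters of Section 4. Let $\Gamma=1+\max(d,\Delta(n))$. We derive a contradiction from the assumption
$$T(n)\le\varepsilon En,\qquad\text{where }\varepsilon=\frac1{10^5\log\Gamma}.\tag{4}$$
Since $T(n)\ge n$, the assumption implies $\log\Gamma\le E/10^5$. We use balls of radius $r=\lfloor b/(20\log\Gamma)\rfloor$. Then
$$1\le\frac b{40\log\Gamma}\le r\le b\qquad\text{and}\qquad\Gamma^r\le\beta^{1/20}.\tag{5}$$

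**Periods and Levels.** Consider a round $\tau\ge w_E$. Let $H$ be the heap just before the machine reads the first symbol of its scan. The steps of the scan run from that read to the last bit printed for the round. Centres always refer to these steps, with starting heap $H$.

For $0\le e\le E$, the *period* $P_e$ consists of the steps from the first read of round $\tau-w_e+1$ up to, but excluding, the scan of round $\tau$. Thus $P_0\subseteq P_1\subseteq\dots\subseteq P_E$.

The *level* of a node $c$ of $H$ is the least $e$ such that $B_H(c)$ contains a node written during $P_e$. It is $\infty$ if there is no such $e$. The heap, the periods and the levels do not depend on $R_\tau$.

By (3), the values of the cache on $K_e$ at the start of the scan are precisely the $m_e$ random bits stored into $K_e$ during $P_e$. We regard these bits as a function $x\colon K_e\to\{0,1\}$.

**Lemma 5.1.** *We can fix a round $\tau\ge w_E$, a class $e$, and all random choices before the scan of round $\tau$ other than $x$, so that at least a quarter of all $x$ have the following properties.*

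1. *The periods $P_{e-1}$ and $P_e$ have at most $b^6m_{e-1}$ and $b^6m_e$ steps, respectively.*
2. *For at least $2^a/8$ names $R$, there is a $\rho$ such that the scan of $R$ has at most $E^2/2$ $\rho$-centres, of which at most $E$ have level $e$.*

*Proof.* Choose the input at random, and choose $\tau$ uniformly from $\{w_E,\dots,N\}$. This set has at least $n/(4L)$ elements. Put $\theta=4\varepsilon EL$.

Each step of the computation belongs to at most one scan. For each $f\in\{0,\dots,E\}$, it belongs to $P_f$ for at most $w_f$ values of $\tau$. By (4), the expected length of the scan is thus at most $\theta$, and that of $P_f$ is at most $\theta w_f$.

By Markov's inequality, the scan exceeds $8\theta$ steps with probability at most $1/8$. Likewise, $P_f$ exceeds $8(E+1)\theta w_f$ steps with probability at most $1/(8(E+1))$. With probability at least $3/4$, none of these events occurs.

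In that case, each $P_f$ has at most $8E(E+1)\theta m_f\le b^6m_f$ steps. Moreover, by Lemma 3.4 and (5), there is a $\rho$ for which the number of $\rho$-centres is at most
$$\kappa+\frac{8\theta}r\le\kappa+32\varepsilon E\cdot19Eb\cdot\frac{40\log\Gamma}b\le\kappa+\frac{E^2}4\le\frac{E^2}2.$$
Every centre has just one level. So at least half of the classes $e$ are the level of at most $E$ of these centres.

Now choose $e$ uniformly as well. With probability at least $3/8$, Property 1 holds and $R_\tau$ is a name as in Property 2. By averaging, we can fix everything except $x$ and $R_\tau$ so that this probability remains at least $3/8$.

For at least a quarter of all $x$, the probability over $R_\tau$ is then at least $1/8$. Otherwise the total would be less than $1/4+1/8$. These $x$ have both properties, since Property 1 does not depend on $R_\tau$. ∎

We keep these choices fixed, write $m=m_e$, and call $x$ *admissible* if it has both properties. Let $H_0$ be the heap at the start of $P_e$. The machine has read no bit of $x$ at that time, so $H_0$ is the same for all $x$.

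**The Decoder.** We want to replay scans from $H_0$ and a short message. A decoder cannot see whether a ball has changed since $H_0$. We therefore tell it the positions, in the sequence of centres, at which a centre of level $e$ appears.

A *pattern* is a pair $(\rho,\sigma)$ with $0\le\rho<r$, $\sigma\subseteq\{1,\dots,E^2/2\}$ and $|\sigma|\le E$. The number of patterns is at most
$$r\,(E^2/2+1)^E\le b\,2^{2b}.\tag{6}$$
Given $x$, a name $R$ *has* the pattern $(\rho,\sigma)$ if $\sigma$ is exactly the set of positions of the nodes of level $e$ in the sequence of $\rho$-centres of the scan of $R$.

A *table* is a finite map from node names to balls. A *message* consists of a control state, values for the registers, a pattern $(\rho,\sigma)$, and tables $U_0,U_1,\dots,U_j$, where $j=|\sigma|$.

Given a message and a name $R$, the *decoder* simulates the scan of $R$ from the given state and registers. It gives new nodes names of their own and keeps track of its own writes. It also builds the forest of discovered nodes, so it recognizes each $\rho$-centre at the moment of discovery. For the $i$-th centre $c$, it obtains a ball as follows.

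1. If $i$ is the $u$-th smallest element of $\sigma$, it looks up $c$ in $U_u$.
2. Otherwise, if $c$ has an entry in $U_0$, it uses that entry.
3. Otherwise, it uses $B_{H_0}(c)$.

It takes the initial content of each discovered node from the ball of its nearest centre, as in Lemma 3.4.

The decoder *abstains* if a required entry or node is missing, if the simulation does not complete the scan, or if Rule 1 is used fewer than $j$ times. Otherwise it returns the $D$ printed bits that correspond to $S_e(R)$. Each message thus defines a predictor, and this predictor does not depend on $x$.

For a given $x$ and pattern, the *full message* is defined as follows. It has the true control state and registers at the start of the scan. Its table $U_0$ holds $B_H(c)$ for all nodes $c$ of level less than $e$. Each of $U_1,\dots,U_j$ is the table $U$ that holds $B_H(c)$ for all nodes $c$ of level $e$.

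**Lemma 5.2 (Simulation).** *If $R$ has the pattern $(\rho,\sigma)$, then the predictor of the corresponding full message is right at $R$.*

*Proof.* We show by induction on the steps that the simulation agrees with the true scan. By Lemma 3.4, it suffices to check that the decoder obtains $B_H(c)$ for each centre $c$.

If $c$ has level $e$, its position is in $\sigma$, and Rule 1 finds its ball in $U$. If its level is smaller, Rule 2 finds its ball in $U_0$. If its level is larger, Rule 3 applies. In this last case no node of $B_H(c)$ was created or changed during $P_e$, so $B_H(c)=B_{H_0}(c)$.

Rule 1 is used exactly $j$ times, so the decoder does not abstain. Since the machine decides $\mathsf{Memo}$, the returned bits are the values of $x$ along $S_e(R)$. ∎

The full message is too long. The next lemma shortens it, and it is here that we use the bound on the fan-in.

**Lemma 5.3 (Compression).** *Every admissible $x$ is fitted by the predictor of a message of at most $m\beta^{-4/5}$ bits.*

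*Proof.* By Property 2 and (6), there is a pattern $(\rho,\sigma)$ shared by a set $G$ of names with
$$|G|\ge\frac{2^a}{8b\,2^{2b}}\ge2\gamma\,2^a.$$
Take the full message for this pattern, and let $j=|\sigma|\le E$. Split $U$ into $\beta$ *buckets*, each with at most $\lceil|U|/\beta\rceil$ entries.

Suppose the decoder does not abstain on $R$ with the full message. It then uses Rule 1 exactly $j$ times. Let the *signature* of $R$ be the sequence of the $j$ buckets in which these lookups succeed. For each of the $\beta^j$ possible signatures $y$, let $A_y$ be the set of names with signature $y$, and put $G_y=G\cap A_y$.

The sets $A_y$ are disjoint, and by Lemma 5.2 they cover $G$. The signatures with $|G_y|<\gamma|A_y|$ account for fewer than $\gamma2^a$ elements of $G$. So do the signatures with $|G_y|<\gamma2^a\beta^{-j}$. Since $|G|\ge2\gamma2^a$, some signature $y$ is of neither kind. It satisfies
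$$|G_y|\ge\gamma|A_y|\qquad\text{and}\qquad|G_y|\ge\gamma2^a\beta^{-j}\ge2\beta^{2E-3}\ge2m.\tag{7}$$

Modify the full message by replacing $U_u$ with the bucket $y_u$, for $1\le u\le j$. On any name, the decoder now runs as before until a lookup fails. So the new predictor is the restriction of the old one to exactly the set $A_y$. It is right on $G_y$ by Lemma 5.2, and hence it fits $x$ by (7).

It remains to bound the length of this message. Each step writes at most one node. By (1), (5) and Property 1,
$$|U_0|\le b^6m_{e-1}\beta^{1/20}=b^6m\beta^{-19/20}\qquad\text{and}\qquad|U|\le b^6m\beta^{1/20}.$$
Since $m\ge\beta$, each bucket has at most $2b^6m\beta^{-19/20}$ entries.

An entry describes at most $\beta^{1/20}$ nodes. Node names are at most $T(n)\le En$, so by (2) a node and its content take $O(b^2)$ bits. There are at most $E+1$ tables. The state, the registers and the pattern take $b^{O(1)}$ bits. Altogether, the length is at most
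$$b^{O(1)}\,m\beta^{-9/10}\le m\beta^{-4/5}.\qquad∎$$

**Theorem 5.4 (Time–Sharing Trade-Off).** *If a pointer machine decides $\mathsf{Memo}$ on-line in time $T(n)$ and with fan-in $\Delta(n)\ge2$, then*
$$T(n)=\Omega\!\left(\frac n{\log\Delta(n)}\sqrt{\frac{\log n}{\log\log n}}\right).$$

*Proof.* Suppose that (4) holds for some sufficiently large $n$. There are fewer than $2^{m\beta^{-4/5}+1}$ messages of at most $m\beta^{-4/5}$ bits. By Lemma 4.5, their predictors together fit at most a fraction
$$2^{\,m\beta^{-4/5}+1-m\beta^{-1/2}/8}$$
of all $x$. Since $m\ge\beta$, this is less than $1/4$. By Lemmas 5.1 and 5.3, however, they fit at least a quarter of all $x$.

Hence $T(n)>En/(10^5\log\Gamma)$ for all large $n$. The claim follows from (2) and $\log\Gamma=O(\log\Delta(n))$. ∎

The separation is now immediate.

**Corollary 5.5.** *There is a language that a storage modification machine decides in real time, but that every Kolmogorov–Uspensky machine needs time $\Omega\big(n\sqrt{\log n/\log\log n}\big)$ to decide on-line. In particular, some SMM is not simulated by any KUM in real time, or even on-line with constant amortized overhead.*

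*Proof.* Take $\mathsf{Memo}$. The upper bound is Proposition 4.3. The lower bound follows from Remark 3.3 and Theorem 5.4 with constant $\Delta$. A simulation of either kind would give a KUM deciding $\mathsf{Memo}$ on-line in time $O(n)$. ∎

**Remark 5.6.** A modest amount of sharing does not help either. By Theorem 5.4, a machine that decides $\mathsf{Memo}$ on-line in linear time must have fan-in $2^{\Omega(\sqrt{\log n/\log\log n})}$, which exceeds every power of $\log n$.

## 6 Conclusion

We have shown that storage modification machines are strictly stronger than Kolmogorov–Uspensky machines, both in real time and in on-line linear time. The task that separates them is the lookup of cached results for maximally shared values. Such lookups may be disregarded when time is measured up to a polynomial [1]. Performing them on-line in constant time requires unbounded fan-in.

Two questions remain. The overhead of an on-line simulation lies between $\Omega(\sqrt{\log n/\log\log n})$ and the $O(\log n)$ given by balanced trees, and we have not closed this gap. Our proof also needs the answers of a scan to be produced before later updates are read. It does not decide whether the two models have the same linear time when the whole input is available in advance.
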